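# The Euler–Maxwell limit of the Vlasov–Maxwell–Landau system holds for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Vlasov–Maxwell–Landau system for electrons in $\mathbb R^3$, with Coulomb collisions and Knudsen number $\varepsilon$. For well-prepared data whose amplitude is small but independent of $\varepsilon$, we prove that the solution is global and converges to an Euler–Maxwell flow uniformly in $(t,x)\in[0,\infty)\times\mathbb R^3$. The limit was previously known for $t\le\varepsilon^{-1/3}$. In Sobolev norms, the solution stays $O(\sqrt\varepsilon)$-close for all time to an explicitly damped Euler–Maxwell flow. Consequently, convergence in $L^2$ holds exactly on time scales $o(1/\varepsilon)$.

## 1. Introduction

Fix a speed of light $c>0$. We study
$$
\begin{gathered}
\partial_tF+v\cdot\nabla_xF-(E+v\times B)\cdot\nabla_vF=\varepsilon^{-1}Q(F,F),\\
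\partial_tE-c^2\operatorname{curl}B=\textstyle\int vF\,dv,\qquad \partial_tB+\operatorname{curl}E=0,\\
\operatorname{div}E=1-\textstyle\int F\,dv,\qquad \operatorname{div}B=0,
\end{gathered}\tag{1.1}
$$
for $x,v\in\mathbb R^3$. Here $Q$ is the Landau–Coulomb operator
$$Q(G,F)=\nabla_v\cdot\big[(\varphi*G)\nabla_vF-(\varphi*\nabla_vG)F\big],\qquad \varphi(z)=|z|^{-1}\big(I-|z|^{-2}z\otimes z\big).$$

Let $\rho=1+n$, $u$ and $\theta=1+\vartheta$ be the density, velocity and temperature of $F$. Put $V=(n,u,\vartheta,E,B)$ and
$$M_V=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta},\qquad \mu=M_0,\qquad F=M_V+\sqrt\mu\,g .$$
The formal limit as $\varepsilon\to0$ is the Euler–Maxwell system
$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t\theta+u\cdot\nabla\theta+\tfrac23\theta\operatorname{div}u=0,\\
\partial_tu+u\cdot\nabla u+\rho^{-1}\nabla(\rho\theta)+E+u\times B=0,
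\end{gathered}\tag{1.2}
$$
coupled to Maxwell's equations. It preserves the vanishing of the entropy and of the generalized vorticity,
$$s(V)=\tfrac32\log\theta-\log\rho,\qquad Y(V)=\operatorname{curl}u-B .$$

### Previous results

Small irrotational Euler–Maxwell flows are global, by Germain–Masmoudi [GM] and Ionescu–Pausader [IP]. It is natural to ask whether the kinetic solution follows them for all time. The known "global" hydrodynamic limits hold on finite intervals that grow as $\varepsilon\to0$.

- For (1.1), Lei–Liu–Xiao–Zhao [LLXZ] justify the Hilbert expansion for $t\le\varepsilon^{-1/3}$.
- For Vlasov–Poisson–Boltzmann, Guo–Jang [GJ] reach $t\le\varepsilon^{-m}$ with $m<1/2$. Ye–Zhou–Wu [YZW] reach $t\le \varepsilon^{-1/2}$ for the ionic model.
- The results for hard-sphere Vlasov–Maxwell–Boltzmann [DYY] and for the relativistic systems [GX, OWX] also hold on finite $\varepsilon$-dependent intervals.

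These results do not show that the kinetic solution exists afterwards. Estimates uniform in both time and $\varepsilon$ are known in the diffusive scaling (for example [LXZ]), where the amplitude is $O(\varepsilon)$. At the fluid level, Rousset–Sun [RS] proved stability uniform in the viscosity for the isentropic Navier–Stokes–Poisson system.

### The result

Let $\nu,\kappa>0$ be the viscosity and heat conductivity of $Q$ at $\mu$ (see §5). Put
$$\Lambda_e=\sqrt{1+\tfrac53|\xi|^2},\quad \Lambda_b=\sqrt{1+c^2|\xi|^2},\quad
d_e=\frac{2\nu}3|\xi|^2+\frac{2\kappa|\xi|^4}{9\Lambda_e^2},\quad d_b=\frac{\nu|\xi|^2}{2\Lambda_b^2}.$$
With $\mathbb P$ the Leray projection, define
$$\mathbb P_bV=(0,\mathbb Pu,0,\mathbb PE,\mathbb PB),\qquad \mathbb P_e=1-\mathbb P_b,\qquad D=d_e\mathbb P_e+d_b\mathbb P_b .$$

**Theorem 1.** *There are $N_0,C,\delta_0,\varepsilon_0>0$, depending only on $c$, with the following property. Let $U_0=(n_0,u_0,\vartheta_0,E_0,B_0)$ satisfy*
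$$n_0=-\operatorname{div}E_0,\quad s(U_0)=0,\quad Y(U_0)=0,\quad \|U_0\|_{H^{N_0}}+\|\langle x\rangle^{N_0}U_0\|_{L^2}\le\delta\le\delta_0,\tag{1.3}$$
*and let $U$ be the global Euler–Maxwell solution with datum $U_0$. Let $0<\varepsilon\le\varepsilon_0$. Take data for (1.1) that satisfy the divergence constraints, $F(0)\ge0$, and*
$$\|V(0)-U_0\|_{H^8}+\|e^{|v|^2/20}g(0)\|_{H^8_xL^2_v}\le\delta\sqrt\varepsilon,\qquad \|s(V(0))\|_{H^2}+\|y_0\|_{H^2}\le\delta\varepsilon,\tag{1.4}$$
*where $Y(V(0))=\operatorname{curl}y_0$ and $\operatorname{div}y_0=0$. Then (1.1) has a unique global solution with $F\ge0$, in the class described in §5, and for all $t\ge0$:*

1. *(Uniform limit.)* $\ \|\mu^{-1/2}(F-M_U)\|_{W^{5,\infty}_xL^2_v}+\|V-U\|_{W^{5,\infty}}\le C\delta\sqrt\varepsilon$.
2. *(Energy norm.)* $\ \|V-e^{-\varepsilon tD}U\|_{H^7}+\|g\|_{H^7_xL^2_v}\le C\delta\sqrt\varepsilon$.
3. *(Relaxation.)* $\ \|\nabla V\|_{H^1}+\|\nabla_x g\|_{H^1_xL^2_v}\le C\delta(1+\varepsilon t)^{-1/2}$.
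4. *(Sharp time scale.)* $\ \|V-U\|_{H^7}\le C\delta(\sqrt\varepsilon+\varepsilon t)$. *If $U_0\ne0$, then $\liminf_{\varepsilon\to0}\|(V-U)(\tau/\varepsilon)\|_{L^2}>0$ for every $\tau>0$.*

In particular, the $\varepsilon$-independent datum $(M_{U_0},E_0,B_0)$ is admissible for every $\varepsilon\le\varepsilon_0$. To my knowledge, this is the first compressible Euler-type limit for a kinetic plasma model that is valid on $[0,\infty)$ at fixed amplitude. Hilbert expansions remain more accurate on their shorter intervals, and I do not claim that the rate in item 1 is optimal for exactly Maxwellian data.

### Method

We compare $V$ with a corrected version $\bar V$ of $e^{-\varepsilon tD}U$. The sharp $L^4$ decay of $U$ shows that $\bar V$ solves the viscous fluid equations up to an error of size $\sqrt\varepsilon$ in $L^1_tL^2_x$.

Viscosity alone controls only perturbations of size $\varepsilon$, so we split $w=V-\bar V$. Its oscillating part is $O(\sqrt\varepsilon)$ in $L^2_tL^6_x$ by Strichartz estimates. Its non-oscillating part is determined by $s$ and $Y$, which stay of size $\varepsilon$ after a normal form. Dissipation then gives that part the same $L^2_tL^6_x$ bound. This bound closes the energy estimates.

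We use several known ideas: the macro–micro decomposition [LYY], a top-order kinetic estimate with an extra power of $\varepsilon$ [DYY], velocity weights depending on time and on the derivative order [DYZ, G2, D], compensating functionals [SK], and the separation of dispersive and $O(\varepsilon)$ parts [RS].

## 2. Notation and linear facts

The symbol $\|\cdot\|$ denotes the $L^2$ norm in $x$ or in $(x,v)$. Sobolev norms involve only $x$-derivatives, $L^pH^k$ means $L^p_tH^k_x$, $\langle t\rangle=1+t$, and $J=(1-\Delta)^{1/2}$. For $h=(h_n,h_u,h_\vartheta,h_E,h_B)$, put $h^\flat=(h_n,h_u,h_\vartheta)$. Call $h$ *constrained* if $\operatorname{div}h_E=-h_n$ and $\operatorname{div}h_B=0$. Implicit constants are independent of $\varepsilon,\delta,t$. We use the Sobolev, Gagliardo–Nirenberg and Moser inequalities freely.

The Euler–Maxwell system is $\partial_tV+\mathcal AV=\mathcal N(V)$, where
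$$
\begin{aligned}
\mathcal AV&=\big(\operatorname{div}u,\ \nabla(n+\vartheta)+E,\ \tfrac23\operatorname{div}u,\ -c^2\operatorname{curl}B-u,\ \operatorname{curl}E\big),\\
\mathcal N(V)&=-\mathcal C(V)V+(0,-u\times B,0,nu,0),\\
\mathcal C(V)h&=\big(u\cdot\nabla h_n+n\operatorname{div}h_u,\ u\cdot\nabla h_u+(\tfrac\theta\rho-1)\nabla h_n,\ u\cdot\nabla h_\vartheta+\tfrac23\vartheta\operatorname{div}h_u,\ 0,\ 0\big).
\end{aligned}
$$
It is symmetrized by $\mathcal S=\operatorname{diag}(\theta/\rho,\rho,3\rho/2\theta,1,c^2)$, and $\mathcal A$ is skew-adjoint for $\mathcal S|_{V=0}$.

On the range of $\mathbb P_j$, $j\in\{e,b\}$, the eigenvalues of $\mathcal A$ are $0$ and $\pm i\Lambda_j$. The spectral projections $\Pi^j_0,\Pi^j_\pm$ are $\mathbb P_j$ times polynomials in $\mathcal A/\Lambda_j$, so they are Mikhlin multipliers. Put $\Pi_0=\Pi_0^e+\Pi_0^b$.

The constrained kernel of $\mathcal A$ is given by $u=0$, $E=-\nabla(n+\vartheta)$, $n=\Delta J^{-2}\vartheta$ in the longitudinal part, and by $E=0$, $u=-c^2\operatorname{curl}B$ in the transverse part. Since $\frac32h_\vartheta-h_n$ and $Y(h)$ vanish on the range of $\mathcal A$, every constrained $h$ satisfies
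$$|\widehat{\Pi_0h}|\lesssim|\tfrac32\hat h_\vartheta-\hat h_n|+\langle\xi\rangle^{-1}|\widehat{Y(h)}|.\tag{2.1}$$

For $\Lambda\in\{\pm\Lambda_e,\pm\Lambda_b\}$ we use the standard Klein–Gordon estimates (see [KT, MNO]):
$$\|e^{it\Lambda}h\|_{L^p}\lesssim\langle t\rangle^{-3/2+3/p}\|h\|_{W^{3,p'}},\qquad 2\le p<\infty,\tag{2.2}$$
$$\|z\|_{L^aL^p}\lesssim\|z(t_0)\|_{H^1}+\|R_1\|_{L^1H^1}+\|R_3\|_{L^{4/3}L^{3/2}}.\tag{2.3}$$
In (2.3), $2/a+3/p=3/2$, $2\le p\le6$, $(\partial_t+i\Lambda)z=R_1+R_3$, and $\hat R_3$ is supported in $|\xi|\le2$.

## 3. The Euler–Maxwell flow

The theorem of [IP] is stated for a quadratic pressure. We need the pressure $\rho^{5/3}$ and the sharp $L^4$ rate, so we give a proof. It uses the space-time resonance method and the nondegeneracy of the resonances identified in [IP]. Put $r=0.51$.

**Proposition 2.** *Under (1.3), $U$ is global, $e^{t\mathcal A}U(t)\to U_+$ in $L^2$ with $\|U_+\|\approx\|U_0\|$, and*
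$$\|U\|_{L^\infty H^{14}}+\|\langle t\rangle^rU\|_{(L^2\cap L^\infty)W^{14,100}}+\sup_{T\ge0}\langle T\rangle^{1/4}\|U\|_{L^2([T,\infty);W^{14,4})}\lesssim\delta.\tag{3.1}$$

*Proof.* The conditions $s=Y=0$ propagate. Put $Z=(n,u,\frac23n,E,B)$. Then $U-Z=O(n^2)$, $\Pi_0Z=0$, and
$$\partial_tZ+\mathcal AZ=\mathcal Q(Z,Z)+O(n^2)\nabla n,$$
where $\mathcal Q$ is a constant-coefficient bilinear expression with at most one derivative.

Let $\mathsf f=e^{t\mathcal A}Z$. For dyadic $T\ge1$, let $I_T$ be the part of $[T-1,2T-1]$ inside the bootstrap interval. Assume, with $\delta_1=C_1\delta$, that
$$\|Z\|_{H^{N_0}}\le\delta_1,\qquad\|\langle x\rangle^lZ\|\le\delta_1\langle t\rangle^l\quad(l\le N_0),\tag{3.2}$$
and that for $t,t'\in I_T$,
$$\|\partial_t\mathsf f\|_{L^1(I_T)L^2}\le\delta_1T^{-1/2},\quad\|\mathsf f(t)-\mathsf f(t')\|\le\delta_1T^{-4/5},\quad\|\hat{\mathsf f}(t)-\hat{\mathsf f}(t')\|_\infty\le\delta_1T^{1/4}.\tag{3.3}$$
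We improve $\delta_1$ to $C(\delta+\delta_1^2)$, omitting the powers of $\delta_1$. Below, $\gamma>0$ denotes exponents that can be made arbitrarily small by taking $N_0$ large, and $A\lessapprox B$ means $A\lesssim T^\gamma B$.

**Decay.** Put $\mathsf f_1=\mathsf f(0)$ and $\mathsf f_S=\mathsf f(S-1)-\mathsf f(S/2-1)$ for dyadic $2\le S\le T$. On $I_T$,
$$Z=\sum_{S\le T}Z_S+Z_*,\qquad Z_S=e^{-t\mathcal A}\mathsf f_S,\qquad Z_*=e^{-t\mathcal A}\big(\mathsf f(t)-\mathsf f(T-1)\big).$$
The weighted energy inequality for the linear flow and (3.2) give $\|\langle x\rangle^l\mathsf f_S\|\lesssim S^l$. Interpolating with (3.2) and (3.3), we get $\|\mathsf f_S\|_{W^{20,p'}}\lesssim S^{3/2-3/p-4/5+\gamma}$. Hence, on $I_T$,
$$\|Z_S(t)\|_{W^{16,p}}\lesssim(S/T)^{3/2-3/p}S^{-4/5+\gamma},\qquad\|Z_S\|_{L^aW^{16,p}}\lesssim S^{-4/5+\gamma},\tag{3.4}$$
where the second bound is for Strichartz pairs $(a,p)$.

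Cut $I_T$ into about $T^{3/10}$ intervals, on each of which $\|\partial_t\mathsf f\|_{L^1H^{17}}\lessapprox T^{-4/5}$. Applying (2.3) on each gives
$$\|Z_*\|_{L^aW^{16,p}}\lessapprox T^{-4/5+3/(10a)},\qquad\text{and so}\quad\|Z_*\|_{L^2W^{16,4}}\lessapprox T^{-9/16}.\tag{3.5}$$
It follows that
$$\|Z\|_{L^2(I_T)W^{14,4}}\lesssim T^{-1/4},\qquad\|Z\|_{(L^2\cap L^\infty)(I_T)W^{14,100}}\lesssim T^{-0.52}.\tag{3.6}$$
For the first bound, sum the first estimate in (3.4). For the second, use that estimate when $S\le T^{2/3}$, and use the pairs $(2,6)$ and $(\infty,2)$ for the other pieces.

Thus $Z\in L^1W^{1,\infty}$, and the usual Sobolev and weighted energy inequalities improve (3.2). The first bound in (3.6) improves the first bound in (3.3).

**Reduction to free waves.** It remains to estimate the Duhamel integral over $[t,t']\subset I_T$, for large $T$. By (3.6), the cubic term is $O(T^{-1})$ in $L^1L^2$ and $O(1)$ in $L^1L^1$.

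Let $Z'=Z_*+\sum_{S>T^{0.95}}Z_S$. By (3.5) and (3.4) with $(a,p)=(8/3,4)$, we have $\|Z'\|_{L^2W^{1,4}}\lessapprox T^{-9/16}$. Also $\|Z'\|_{H^1}\lessapprox T^{-0.76}$. So the quadratic terms containing $Z'$ are $\lessapprox T^{-13/16}$ in $L^1L^2$ and $\lessapprox T^{0.24}$ in $L^1L^1$. These contributions are acceptable. By (3.2), input frequencies above $R=T^{10/N_0}$ are negligible.

Up to bounded multipliers in $\xi$, we are left with $O(\log^2T)$ integrals
$$I(\xi)=\int_t^{t'}\!\!\int e^{i\tau\Phi}m(\xi,\eta)f_1(\xi-\eta)f_2(\eta)\,d\eta\,d\tau,\qquad\Phi=\sum_{j=0}^2\iota_j\Lambda_j(\zeta_j).$$
Here $(\zeta_0,\zeta_1,\zeta_2)=(-\xi,\xi-\eta,\eta)$, $\iota_j=\pm1$, $\Lambda_j=(1+c_j^2|\cdot|^2)^{1/2}\in\{\Lambda_e,\Lambda_b\}$, and $m$ is a polynomial. The $f_j$ do not depend on time and are supported in $|\zeta|\lesssim R$. For some $S_1\le S_2\le T^{0.95}$,
$$\|f_j\|_\infty\lesssim S_j^{1/4},\qquad\|f_j\|\lesssim S_j^{-4/5},\qquad|\partial^\alpha f_j(\zeta)|\lesssim S_j^2(S_j+|\zeta|^{-1})^{|\alpha|}\quad(|\alpha|\le N_0-2).$$
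It suffices to prove
$$\|I\|\lessapprox T^{-4/5-1/1100},\qquad\|I\|_\infty\lessapprox1.\tag{3.7}$$

**The resonant set.** We claim that where $\Phi=0$ and $\nabla_\eta\Phi=0$, the vectors $\zeta_1,\zeta_2,\nabla_\xi\Phi$ are nonzero and $\nabla_\eta^2\Phi$ is definite.

At such a point $\iota_1\nabla\Lambda_1=\iota_2\nabla\Lambda_2=:\mathbf v$. If $\mathbf v=0$, all $\zeta_j$ vanish and $\Phi$ is an odd integer. So $\mathbf v\ne0$, and $\zeta_1,\zeta_2\neq 0$.

For $j=1,2$ we have $\Lambda_j=(1-|\mathbf v|^2/c_j^2)^{-1/2}$. The Hessian of $\Lambda_j$ has eigenvalues $c_j^2/\Lambda_j^3$ along $\mathbf v$ and $c_j^2/\Lambda_j$ across it. Both are strictly increasing in $c_j$. So $\nabla_\eta^2\Phi$ is definite unless $\iota_1=-\iota_2$ and $c_1=c_2$. That case forces $\xi=0$ and $\Phi=\pm1$.

If also $\nabla_\xi\Phi=0$, then $\zeta_j=\iota_j\Lambda_j\mathbf v/c_j^2$ for all three $j$. Hence $\sum\iota_j\Lambda_j=\sum\iota_j\Lambda_j/c_j^2=0$. If exactly two speeds agree, the remaining $\Lambda_j$ vanishes. If all three agree, then $\sum\iota_j=0$. Both are impossible, which proves the claim.

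The function
$$|\Phi|+|\nabla_\eta\Phi|+\min\Big(|\zeta_1|,|\zeta_2|,|\nabla_\xi\Phi|,\min_{|e|=1}|e\cdot\nabla^2_\eta\Phi\,e|\Big)$$
is therefore positive, continuous and semialgebraic. By Tarski–Seidenberg [H, Appendix A.2], it is $\gtrsim R^{-K_0}$ on our frequency region, for some $K_0=K_0(c)$.

Cut $f_1,f_2$ smoothly into $\lessapprox1$ pieces supported in balls of radius $R^{-3K_0}$. All derivatives of $\Phi$ of positive order are bounded. So on a neighborhood of size $\approx R^{-K_0}$ of each pair of balls, one of the three summands is $\gtrsim R^{-K_0}$.

*First summand.* Integrate in $\tau$. The localized symbol $m/\Phi$ has a kernel of $L^1$ norm $\lessapprox1$. Thus $\|I\|_\infty\lessapprox1$, and (3.4) with $p=4$ gives $\|I\|\lessapprox T^{-3/2}$.

*Second summand.* The region $\min(|\zeta_1|,|\zeta_2|)\lesssim T^{-0.95}$ contributes $\lessapprox T^{1-2.85+1/2}$ to both norms. Elsewhere, each integration by parts in $\eta$ gains $T^{-0.05+\gamma}$.

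*Third summand.* Put $\lambda=\max(S_2/T,T^{-1/2})$. Repeated integration by parts in $\eta$ removes the region $|\nabla_\eta\Phi|\ge T^\gamma\lambda$. The $\tau$-integral is $O(\min(T,|\Phi|^{-1}))$. So $|I|$ is bounded, up to a factor $T^\gamma$, by a sum of $O(\log T)$ terms
$$\beta^{-1}\int\mathbf 1_{\Omega_\beta}|f_1||f_2|\,d\eta,\qquad\Omega_\beta=\{|\Phi|\le\beta,\ |\nabla_\eta\Phi|\lesssim T^\gamma\lambda\},\quad\beta\ge1/T .$$
If $\Omega_\beta$ meets the support, then $\Phi(\xi,\cdot)$ has a nearby nondegenerate extremum $p(\xi)$, and $|\eta-p(\xi)|\lessapprox\lambda$ on $\Omega_\beta$. We have three measure bounds.

- For fixed $\xi$, the section of $\Omega_\beta$ has measure $\lessapprox\lambda\min(\beta,\lambda^2)$. This follows from polar coordinates about $p(\xi)$.
- For fixed $\eta$, it has measure $\lessapprox\lambda^2\beta$. Indeed, $\xi$ lies in a ball of radius $\lessapprox\lambda$, and $|\nabla_\xi\Phi|$ is bounded below.
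- Its projection to $\xi$ lies in $\{|\Phi(\xi,p(\xi))|\lessapprox\beta+\lambda^2\}$, which has measure $\lessapprox\beta+\lambda^2$.

Hölder's inequality and Schur's test now give
$$\|I\|_\infty\lessapprox\min\big(\lambda(S_1S_2)^{1/4},\ (T\lambda)^{1/2}S_1^{1/4}S_2^{-4/5}\big)\le1,$$
$$\text{(a)}\ \ \|I\|\lessapprox\lambda^2(S_1S_2)^{1/4},\qquad\qquad\text{(b)}\ \ \|I\|\lessapprox\lambda^{3/2}S_1^{1/4}S_2^{-4/5}.$$
Estimating the product in $L^2L^3\times L^2L^6$ by (3.4) also gives
$$\text{(c)}\ \ \|I\|\lessapprox S_1^{-3/10}S_2^{-4/5}.$$
For $S_2\le T^{1/4}$, (a) gives $T^{-7/8}$. For $T^{1/4}\le S_2\le T^{1/2}$, (b) gives $T^{-7/8}$. For $S_2\ge T^{1/2}$, the mean $\text{(b)}^{6/11}\text{(c)}^{5/11}$ gives $\lambda^{9/11}S_2^{-4/5}=T^{-4/5}\lambda^{1/55}$, where $\lambda\le T^{-1/20}$.

This proves (3.7) and closes the bootstrap. Now (3.1) follows from (3.2) and (3.6), and scattering follows from (3.3). The $L^2$ energy inequality, used in both time directions, gives $\|U(t)\|\approx\|U_0\|$. ∎

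## 4. The damped approximate solution

Let $\mathcal BV=(0,-\nu(\Delta u+\frac13\nabla\operatorname{div}u),-\frac23\kappa\Delta\vartheta,0,0)$.

**Lemma 3.** *There is a constrained $\bar V$ with $\|\bar V-e^{-\varepsilon tD}U\|_{L^\infty H^8}\lesssim\delta\varepsilon$ and*
$$\partial_t\bar V+\mathcal A\bar V+\varepsilon\mathcal B\bar V=\mathcal N(\bar V)+\bar R,$$
*such that*
$$\|\bar V\|_{L^\infty H^{9}}+\sqrt\varepsilon\|\nabla\bar V\|_{L^2H^8}+\|\langle t\rangle^r\bar V\|_{(L^2\cap L^\infty)W^{8,\infty}}+\|\bar V\|_{L^2W^{1,6}}\lesssim\delta,\tag{4.1}$$
$$\|\bar R\|_{(L^1\cap L^2)H^7}+\|s(\bar V)\|_{L^2H^3}+\|Y(\bar V)\|_{L^2H^3}\lesssim\delta\sqrt\varepsilon.\tag{4.2}$$
*In particular, $\|\bar V\|_{L^1W^{8,\infty}}\lesssim\delta$.*

*Proof.* The oscillating eigenvectors of $\mathcal A$ have $(|n|,|u|,|\vartheta|,|E|)\propto(|\xi|,\Lambda_e,\frac23|\xi|,1)$ or $(|u|,|E|,|B|)\propto(1,\Lambda_b,|\xi|)$. Evaluating the quadratic form of $\mathcal B$ on them gives $\Pi^j_\pm\mathcal B\Pi^j_\pm=d_j\Pi^j_\pm$. Define
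$$K=\sum_{j\in\{e,b\}}\ \sum_{l=\pm1}\ \sum_{l'\in\{0,-l\}}\frac{\Pi^j_{l'}\mathcal B\Pi^j_l}{i(l-l')\Lambda_j},\qquad\bar U=e^{-\varepsilon tD}U,\qquad\bar V=(1+\varepsilon K)\bar U.$$
These operators preserve the constraints, and $[\mathcal A,K]+\mathcal B-D=(\mathcal B-D)\Pi_0$. Therefore
$$\bar R=\big[(1+\varepsilon K)e^{-\varepsilon tD}\mathcal N(U)-\mathcal N(\bar V)\big]+\varepsilon(\mathcal B-D)\Pi_0\bar U+\varepsilon^2(\mathcal BK-KD)\bar U.$$

The symbols $e^{-\tau D}$, $\tau^{-1}J^{-2}(1-e^{-\tau D})$ and $|\xi|^{-2}K$ are Mikhlin multipliers, uniformly in $\tau>0$. Also $d_j\gtrsim|\xi|^2/\langle\xi\rangle^2$. The energy inequality for $(\partial_t+\mathcal A+\varepsilon D)\bar U=e^{-\varepsilon tD}\mathcal N(U)\in L^1H^{13}$ thus gives $\sqrt\varepsilon\|\nabla\bar U\|_{L^2H^{12}}\lesssim\delta$. With (3.1), this proves (4.1).

The last term of $\bar R$ is $O(\delta\varepsilon^2(1+\varepsilon t)^{-2})$ in $H^7$. Since $\Pi_0U=\Pi_0(U-Z)$ is quadratic, the other terms are bounded in $H^7$ by a constant times
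$$\varrho(t)=\min(1,\varepsilon\langle t\rangle)\|U(t)\|_{W^{13,4}}^2 .$$
By (3.1), $\|\varrho\|_{L^1}\lesssim\delta^2\sum_{T\text{ dyadic}}\min(1,\varepsilon T)T^{-1/2}\lesssim\delta^2\sqrt\varepsilon$. Moreover $\varrho\lesssim\delta\sqrt{\varepsilon\langle t\rangle}\,\|U\|_{W^{13,\infty}}$, so $\|\varrho\|_{L^2}\lesssim\delta^2\sqrt\varepsilon$.

Finally, put $\phi(V)=\frac32\vartheta-n-s(V)$, which vanishes to second order at $0$. Up to terms linear in $\varepsilon K\bar U$, we have $Y(\bar V)=0$ and $s(\bar V)=e^{-\varepsilon td_e}\phi(U)-\phi(\bar V)$. The last expression is $O(\varrho)$ in $H^3$. This proves (4.2). ∎

## 5. The kinetic system

### Collision estimates

Put $\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$ and $L=-\Gamma(\sqrt\mu,\cdot)-\Gamma(\cdot,\sqrt\mu)$. Let $P$ be the orthogonal projection onto $\ker L=\operatorname{span}\{1,v,|v|^2\}\sqrt\mu$, and write $h^\perp=h-Ph$. Define
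$$|h|_\sigma^2=\int\langle v\rangle^{-3}\big(|\nabla_vh|^2+|v\times\nabla_vh|^2\big)+\langle v\rangle^{-1}h^2\,dv,\qquad\|h\|_\sigma=\big\||h|_\sigma\big\|_{L^2_x}.$$
For $\omega=\langle v\rangle^le^{q\langle v\rangle^2}$ with $0\le q\le\frac1{40}$, we use the following known estimates ([G1], [SG, Lemmas 9–10], [W]):
$$\langle Lh,h\rangle\ge c_0|h^\perp|_\sigma^2,\qquad\langle Lh,\omega^2h\rangle\ge c_0|\omega h|_\sigma^2-C|h|_\sigma^2,\tag{5.1}$$
$$|\langle\Gamma(f,g),\omega^2h\rangle|\lesssim|\mu^{1/4}f|_{L^2_v}\,|\omega g|_\sigma\,|\omega h|_\sigma.\tag{5.2}$$

To obtain (5.2) in exactly this form, put $a=\varphi*(\sqrt\mu f)$ and write the pairing as
$$-\int\big[a(\nabla_v-\tfrac v2)g-(\operatorname{div}a)g\big]\cdot(\nabla_v+\tfrac v2)(\omega^2h)\,dv.$$
By Cauchy–Schwarz, $|a\zeta\cdot\zeta|\lesssim|\mu^{1/4}f|_{L^2}\langle v\rangle^{-3}(|\zeta|^2+|v\times\zeta|^2)$. By Young's inequality, $|\operatorname{div}a|\lesssim|\mu^{1/4}f|_{L^2}(\langle v\rangle^{-2}+\mu^{1/8}b)$ with $|b|_{L^3}\le1$. Now use that $\nabla\omega$ is parallel to $v$, and that $H^1\subset L^6$.

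### Equations

Write $F=\mu+\sqrt\mu f$. Then $f=\mathfrak m+g$, where $\mathfrak m=\mu^{-1/2}(M_V-\mu)$ and $Pg=0$. For small $V^\flat$, the function $\mathfrak m$ is smooth in $(V^\flat,v)$, and all its derivatives are $O(e^{-|v|^2/5})$. Its part $\mathfrak m^\perp$ vanishes to second order at $V^\flat=0$, and $V^\flat$ is a smooth function of $Pf$.

Put $\mathcal Zh=(E+v\times B)\cdot\nabla_vh-\frac12(E\cdot v)h$. Since $Q(M_V,M_V)=0$,
$$(\partial_t+v\cdot\nabla-\mathcal Z+\varepsilon^{-1}L)f+E\cdot v\sqrt\mu=\varepsilon^{-1}\Gamma(f,f),\tag{5.3}$$
$$(\partial_t+v\cdot\nabla-\mathcal Z+\varepsilon^{-1}L)g=\varepsilon^{-1}\big[\Gamma(f,g)+\Gamma(g,\mathfrak m)\big]-H,\tag{5.4}$$
where $H=\mu^{-1/2}(\partial_t+v\cdot\nabla-(E+v\times B)\cdot\nabla_v)M_V$.

Let $A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$ and $A'=\frac12v(|v|^2-5)\sqrt\mu$. Set
$$\Xi=(\Xi_1,\Xi_2)=(\langle A,g\rangle,\langle A',g\rangle),\qquad\operatorname{Div}\Xi=(0,\operatorname{div}\Xi_1,\tfrac23\operatorname{div}\Xi_2,0,0).$$
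The conservation laws give (1.2) with the forcing $-\rho^{-1}\operatorname{div}\Xi_1$ for $u$ and $-\frac2{3\rho}(\operatorname{div}\Xi_2-u\cdot\operatorname{div}\Xi_1)$ for $\theta$. Writing $O(V)$ for smooth functions of $V$ that vanish at $0$, this is
$$\partial_tV+\mathcal AV=\mathcal N(V)-(1+O(V^\flat))\operatorname{Div}\Xi.\tag{5.5}$$
When (5.5) is inserted into $H$, the fields cancel. So $H$ is linear in $(\nabla V^\flat,\nabla\Xi)$, with coefficients that decay like $\mathfrak m$, and
$$H^\perp=A:\nabla u+A'\cdot\nabla\vartheta+O(V^\flat)(\nabla V^\flat,\nabla\Xi).$$

Let $\hat A=L^{-1}(A,A')$ be the Burnett functions, which satisfy $|\langle v\rangle^l\hat A|_\sigma<\infty$ for all $l$. Put $\nu=\langle A_{12},L^{-1}A_{12}\rangle$, $\kappa=\langle A'_1,L^{-1}A'_1\rangle$, $\mathsf a=(\mathsf a_1,\mathsf a_2)=\langle\hat A,g\rangle$ and $\mathsf a'=\langle v\hat A,g\rangle$. Testing (5.4) against $\hat A$ gives
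$$\Xi=-\varepsilon(\mathbb K\nabla V+\partial_t\mathsf a+\operatorname{div}\mathsf a')+\Theta_0,\qquad\mathbb K\nabla V=\big(\nu(\nabla u+\nabla u^T-\tfrac23I\operatorname{div}u),\ \kappa\nabla\vartheta\big).\tag{5.6}$$
Note that $\operatorname{Div}\mathbb K\nabla=-\mathcal B$. Moving $O(V^\flat)$ inside the divergence in (5.5), we get
$$\partial_tV+\mathcal AV=\mathcal N(V)+R_0+\varepsilon\operatorname{Div}(\mathbb K\nabla V+\partial_t\mathsf a+\Upsilon),\qquad\Upsilon=\operatorname{div}\mathsf a'-\Theta/\varepsilon.\tag{5.7}$$
Here $R_0$ is bilinear in $(\nabla V^\flat,\Xi)$ with coefficients smooth in $V^\flat$. Both $\Theta_0$ and $\Theta$ are sums of terms of the forms
$$O(V)\,\ell(g),\qquad\langle\hat A,\Gamma(g,g)\rangle,\qquad\varepsilon\,O(V^\flat)(\nabla V^\flat,\nabla\Xi),\tag{5.8}$$
where $\ell$ is a linear functional with $|\ell(g)|\lesssim|g|_\sigma$.

### Norms

With $\eta$ a small constant and $C_*$ a large one, define
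$$q(t)=\tfrac1{40}-C_*\sqrt\varepsilon\int_0^t\|E\|_\infty^{3/2}dt',\qquad\omega_j=\langle v\rangle^{3(8-j)}e^{q\langle v\rangle^2},\qquad W^2=1+\eta\varepsilon\langle t\rangle^{-2}\omega_8^2,$$
$$\mathcal G^2=\sum_{|\alpha|\le7}\big(\|\partial^\alpha g\|^2+\eta\|\omega_{|\alpha|}\partial^\alpha g\|^2\big),\qquad\mathcal G_\sigma^2=\sum_{|\alpha|\le7}\|\omega_{|\alpha|}\partial^\alpha g\|_\sigma^2.$$
Let $w=V-\bar V$, $s=s(V)$, $Y=Y(V)$ and $\bar Y=Y(\bar V)$. Let $y=y_0+\mathbb P(u-u(0))+\int_0^t\mathbb PE$, so that $Y=\operatorname{curl}y$. Put
$$\mathfrak Dh=(Jh_n,\nabla h_u,\nabla h_\vartheta,\nabla J^{-1}h_E,\nabla^2J^{-2}h_B),\qquad\varpi=\sqrt{1+\varepsilon t},\qquad\mathfrak n=\|\nabla V\|_{H^1}+\|\nabla g\|_{H^1}.$$
Let $\mathbb S$ be the sum space $W^{3,6}+H^3$. It embeds in $W^{1,\infty}\cap W^{1,6}$, its elements multiply $H^j$ for $0\le j\le3$, and $\|h\|_{\mathbb S}\lesssim\|\nabla h\|_{H^2}$.

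On $[0,T]$, define $X=\delta+X_1+\dots+X_6$, where
$$
\begin{aligned}
X_1&=\|\mathcal G\|_{L^\infty}+\varepsilon^{-1/2}\|\mathcal G_\sigma\|_{L^2},\\
X_2&=\sqrt\varepsilon\,\|(W\nabla^8f,\nabla^8E,\nabla^8B)\|_{L^\infty L^2}+\big\|\|W\nabla^8g\|_\sigma\big\|_{L^2},\\
X_3&=\varepsilon^{-1/2}\|w\|_{L^\infty H^7}+\|\mathfrak Dw\|_{L^2H^7},\\
X_4&=\varepsilon^{-1}\|(s,y)\|_{L^\infty H^2}+\varepsilon^{-1/2}\big(\|\nabla s\|_{L^2H^2}+\|\nabla^2y\|_{L^2H^1}\big),\\
X_5&=\varepsilon^{-1/2}\|w\|_{L^2\mathbb S},\\
X_6&=\|\varpi\mathfrak n\|_{L^\infty}+\varepsilon^{-1/2}\big\|\varpi\|(\nabla g,\nabla^2g)\|_\sigma\big\|_{L^2}+\sqrt\varepsilon\,\|\varpi\,\mathfrak D\nabla V\|_{L^2L^2}.
\end{aligned}
$$

### Local solutions

We work with solutions for which $q>0$, $\mathcal G$ and $\|(W\nabla^8f,J^8V)\|$ are locally bounded in time, and $\mathcal G_\sigma$ and $\|W\nabla^8g\|_\sigma$ are locally square integrable.

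For fixed $\varepsilon$, local existence, uniqueness and positivity follow from the standard iteration (cf. [G1, D, LLXZ]). One solves the linear equation for $F^{k+1}$ with fields $(E^k,B^k)$ and collision term $Q(F^k,F^{k+1})$. By (5.2), $\Gamma(f^k,\sqrt\mu)$ is of lower order, and $\Gamma(f^k,f^{k+1})$ is absorbed when $\|f^k\|_{H^7}$ is below a constant independent of $\varepsilon$. The Lorentz terms are estimated as in Step 1 below.

The quantity $X$ is continuous in $T$, and (1.4) gives $X\lesssim\delta$ at $T=0$. The solution continues as long as $X$ is small and $q\ge\frac1{80}$.

## 6. The a priori estimate

**Proposition 4.** *If $X$ is sufficiently small and $q\ge\frac1{80}$ on $[0,T]$, then*
$$X\lesssim\chi:=\delta+\sqrt\varepsilon X+X^{3/2},\qquad q(T)\ge\tfrac1{40}-CX^{3/2}.$$

We prove $X_j\lesssim\chi$ for $j=1,\dots,6$ in turn. Put $\mathfrak k=\|\mathfrak Dw\|_{H^7}+\mathcal G_\sigma+\|W\nabla^8g\|_\sigma$. The definitions and (4.1) give
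$$\|(V,f)\|_{L^\infty H^7}+\sqrt\varepsilon\|(V,f)\|_{L^\infty H^8}+\|V\|_{L^2W^{1,\infty}}+\|\mathfrak k\|_{L^2}\lesssim X,\qquad\sqrt\varepsilon\|\mathfrak DV\|_{L^2H^7}\lesssim\chi.$$
From $B=\operatorname{curl}u-Y$ and $\|Y\|^2\lesssim\|y\|\|\nabla^2y\|$ we also get
$$\|\nabla w\|_{L^2H^6}\lesssim X_3+\sqrt\varepsilon X,\qquad\sqrt\varepsilon\|\nabla V\|_{L^2H^6}\lesssim\chi,\qquad\|Y\|_{L^4L^2}\lesssim\varepsilon^{3/4}X.\tag{6.1}$$

### Step 1. The microscopic part

Apply $\partial^\alpha$ to (5.4), with $|\alpha|=j\le7$, and pair with $(1+\eta\omega_j^2)\partial^\alpha g$. For small $\eta$, (5.1) gives the dissipation $c_0\varepsilon^{-1}\mathcal G_\sigma^2$.

*Undifferentiated fields.* The weights are radial, so $|\langle\mathcal Zh,\omega^2h\rangle|\lesssim\|E\|_\infty\|\langle v\rangle^{1/2}\omega h\|^2$. For any $\gamma>0$, Young's inequality gives
$$\|E\|_\infty\langle v\rangle\le\gamma\varepsilon^{-1}\langle v\rangle^{-1}+C_\gamma\sqrt\varepsilon\|E\|_\infty^{3/2}\langle v\rangle^2.\tag{6.2}$$
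The first term is absorbed by the dissipation. The second is absorbed by the term containing $q'$, once $C_*$ is large.

*Commutators.* For $0<\beta\le\alpha$, the Lorentz commutators are bounded by
$$\int|\partial^\beta(E,B)|\;|\omega_{j-1}\partial^{\alpha-\beta}g|_\sigma\,|\omega_j\partial^\alpha g|_\sigma\,dx.$$
Put the first factor in $L^\infty_x$ if $|\beta|\le5$, and the second otherwise. The result is $O(X\mathcal G_\sigma^2)$. By (5.2) and the same splitting, the $\Gamma$ terms are $O(\varepsilon^{-1}X\mathcal G_\sigma^2)$.

*Source.* The term $H$ contributes $O(\|(\nabla V^\flat,\nabla\Xi)\|_{H^7}\mathcal G_\sigma)$.

Altogether,
$$\frac d{dt}\mathcal G^2+\frac{c_0}\varepsilon\mathcal G_\sigma^2\lesssim\varepsilon\big(\|\nabla\bar V\|_{H^7}^2+\mathfrak k^2\big).\tag{6.3}$$
Integration gives $X_1\lesssim\chi$. We also have
$$\|\langle t\rangle^{-r}\mathcal G_\sigma\|_{L^2}\lesssim\varepsilon X,\qquad\|g\|_{L^\infty H^7}\lesssim\sqrt\varepsilon X.\tag{6.4}$$
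For the first bound, multiply (6.3) by the decreasing integrable function $\langle t\rangle^{-2r}$, and use $\mathcal G(0)^2\lesssim\varepsilon\delta^2$. For the second, repeat the proof of (6.3) with the weights $\langle v\rangle^{-1}\omega_j$. The corresponding energy $\tilde{\mathcal G}^2$ is $O(\mathcal G_\sigma^2)$. Hence
$$\tfrac d{dt}\tilde{\mathcal G}^2+\tilde{\mathcal G}^2\lesssim\varepsilon\delta^2+\varepsilon\mathfrak k^2+\mathcal G_\sigma^2,$$
which gives $\tilde{\mathcal G}^2\lesssim\varepsilon X^2$.

Next we bound the terms (5.8), using $O(V)=O(\bar V)+O(w)$. Products of $\bar V$ and $g$ are $O(\varepsilon X^2)$ in $(L^1\cap L^2)H^7$, by (4.1) and (6.4). Products of $w$ or $g$ with $g$ are $O(\varepsilon X^2)$ in $L^2H^7$ and in $L^1H^3$, because
$$\|(w,g)\|_{L^\infty H^7}+\|w\|_{L^2\mathbb S}+\|\mathcal G_\sigma\|_{L^2}\lesssim\sqrt\varepsilon X.$$
The last type of term in (5.8) is $\lesssim\varepsilon(\delta\|V\|_{W^{1,\infty}}+X\mathfrak k)$ in $H^7$. In $H^3$ it is $\lesssim\varepsilon\big(X\|\bar V\|_{W^{3,\infty}}+\|w\|_{\mathbb S}\|\nabla(V^\flat,\Xi)\|_{H^3}\big)$. Finally, $\|R_0\|_{H^7}\lesssim(\|\bar V\|_{W^{8,\infty}}+\mathfrak k)\mathcal G_\sigma$. Thus
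$$\|(\Theta_0,\Theta)\|_{L^2H^7\cap L^1H^3}+\|O(V^\flat)\nabla\Xi\|_{L^1H^2}\lesssim\varepsilon X^2,\qquad\|R_0\|_{L^1H^7}\lesssim\sqrt\varepsilon X^2.\tag{6.5}$$

### Step 2. The top order

Let $h=\partial^\alpha f$ with $|\alpha|=8$, and put $\eta_8=\eta\varepsilon\langle t\rangle^{-2}$. Define
$$e=\varepsilon\sum_\alpha\big(\|Wh\|^2+\|\partial^\alpha E\|^2+c^2\|\partial^\alpha B\|^2\big),\qquad d^2=\sum_\alpha\big(\|h^\perp\|_\sigma^2+\eta_8\|\omega_8h\|_\sigma^2\big).$$
Apply $\partial^\alpha$ to (5.3), pair with $\varepsilon W^2h$, and add the Maxwell energy identity. The unweighted part of the coupling term $\partial^\alpha E\cdot v\sqrt\mu$ cancels. Its weighted part, and the term $\eta_8\|Ph\|^2$ coming from (5.1), are $O(\langle t\rangle^{-2}e)$. The operator $L$ gives the dissipation $c_0d^2$.

Put $\mathfrak h=\|\nabla\bar V\|_{H^7}+\mathfrak k$ and $\mathfrak l=\|\bar V\|_{W^{4,\infty}}+\mathfrak k$. Then $\sqrt\varepsilon\|\mathfrak h\|_{L^2}+\|\mathfrak l\|_{L^2}\lesssim X$, and
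$$\|Wh\|_\sigma+\sum_{1\le|\beta|\le7}\|\omega_7\partial^\beta f\|_\sigma\lesssim\mathfrak h,\qquad\sum_{|\beta|\le4}\sup_x|\omega_7\partial^\beta f|_\sigma\lesssim\mathfrak l .$$

*Collisions.* Since $P\Gamma(f,f)=0$, (5.2) bounds this term by $Gd$, where
$$G=\sum_{\beta\le\alpha}\big\||\mu^{1/4}\partial^\beta f|_{L^2_v}|W\partial^{\alpha-\beta}f|_\sigma\big\|\lesssim\min(X,\mathfrak l)\,\mathfrak h+\|f\|_{H^8}\mathcal G_\sigma.$$
For $|\beta|\ge5$ we have split the second factor as $\mathfrak m+g$. So $G\lesssim\delta\mathfrak l+X\mathfrak k+\varepsilon^{-1/2}X\mathcal G_\sigma$, and $\|G\|_{L^2}\lesssim X^2$.

*Lorentz commutators.* These are $O(\varepsilon X\mathfrak h^2)$ for $|\beta|\le4$ and $O(\sqrt\varepsilon X\mathfrak l\mathfrak h)$ for $|\beta|\ge5$. Their time integral is $O(X^3)$.

*The term $\varepsilon\|E\|_\infty\|\langle v\rangle^{1/2}Wh\|^2$.* Its weighted part is absorbed using (6.2). In its unweighted part, $Ph$ contributes $O(\varepsilon X\mathfrak h^2)$. By the definition of $X_6$,
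$$\varepsilon\|E\|_\infty\langle v\rangle^2\lesssim X\varepsilon\varpi^{-1}\langle v\rangle^2\lesssim X\eta_8^{1/4}\langle v\rangle^2\lesssim XW^2.$$
So $h^\perp$ contributes $O(Xd^2)$, which is absorbed.

Gronwall's inequality gives $\sup e+\int d^2\lesssim\delta^2+X^3$. Finally, $\partial^\alpha g=h^\perp-\partial^\alpha\mathfrak m^\perp$, and $\|W\partial^\alpha\mathfrak m^\perp\|_\sigma\lesssim\min(X,\mathfrak l)\mathfrak h$. Hence $X_2\lesssim\chi$. With (6.5), it follows that
$$\|(\nabla\Xi,J\mathsf a,\Upsilon)\|_{L^2H^7}+\sqrt\varepsilon\|(w,\mathsf a)\|_{L^\infty H^8}\lesssim\chi.\tag{6.6}$$

### Step 3. Energy of the fluid error

**Lemma 5.** *Let $h$ be constrained and satisfy*
$$\partial_th+\mathcal Ah=S:=-\mathcal C(V)h+R+\varepsilon\operatorname{Div}(\mathbb K\nabla h+\partial_t\mathsf b+\Psi).$$
*Put $\mathcal T=\int(|\nabla V^\flat|+|\nabla\Xi|)|h^\flat|^2+|n||h_u||h_E|\,dx$. Then*
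$$
\begin{aligned}
\|h\|_{L^\infty L^2}^2+\varepsilon\|\mathfrak Dh\|_{L^2L^2}^2\lesssim{}&\|h(0)\|^2+\varepsilon^2\|\nabla(h,\mathsf b)\|_{L^\infty L^2}^2\\
&+\varepsilon\|(S,\Psi,J\mathsf b)\|_{L^2L^2}^2+\int_0^T\big(|\langle R,\mathcal Sh\rangle|+\mathcal T\big)dt.
\end{aligned}
$$

*Proof.* Let $b(t)=\|(n,\nabla V^\flat,\nabla\Xi)\|_\infty$. It bounds $\nabla_{t,x}\mathcal S$, and $\|b\|_{L^2}\lesssim X$. Pair the equation with $\mathcal Sh$, and integrate the $\partial_t\mathsf b$ term by parts in time. By Korn's inequality and $|\langle\nabla\mathsf b,h_E\rangle|\lesssim\|J\mathsf b\|\|\mathfrak Dh\|$,
$$
\begin{aligned}
\frac d{dt}\Big[\tfrac12\langle\mathcal Sh,h\rangle&-\varepsilon\langle\operatorname{Div}\mathsf b,\mathcal Sh\rangle\Big]+c_0\varepsilon\|\nabla(h_u,h_\vartheta)\|^2\\
&\lesssim|\langle R,\mathcal Sh\rangle|+\mathcal T+\varepsilon\big(\|(\Psi,J\mathsf b)\|+b\|h\|\big)\big(\|(\mathfrak Dh,S)\|+b\|h\|\big).
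\end{aligned}
$$
To recover the other components, let $\mathsf m=|\nabla|J^{-1}$ and
$$I=\langle h_u,\nabla h_n\rangle+\gamma\langle\mathsf mh_u,\mathsf mh_E\rangle-\gamma^2\langle\mathsf m^2J^{-2}h_E,\operatorname{curl}h_B\rangle.$$
Differentiate, using $\partial_th=S-\mathcal Ah$ and the constraints. The three terms produce $-\|Jh_n\|^2$, $-\gamma\|\mathsf mh_E\|^2$ and $-\gamma^2c^2\|\mathsf m^2h_B\|^2$. The remaining terms are
$$O\Big(\big(\|\nabla(h_u,h_\vartheta)\|+\|S\|\big)\|\mathfrak Dh\|+\gamma\|\nabla h_n\|\|\mathsf mh_E\|+\gamma^2\|\mathsf mh_E\|^2\Big).$$
For a small fixed $\gamma$, we obtain $I'+c_0\|\mathfrak Dh\|^2\lesssim\|\nabla(h_u,h_\vartheta)\|^2+\|S\|^2$, with $|I|\lesssim\|h\|\|h\|_{H^1}$. Add a small multiple of $\varepsilon$ times this inequality and integrate in time. ∎

By (5.7) and Lemma 3,
$$\partial_tw+\mathcal Aw=\mathcal N(V)-\mathcal N(\bar V)+R_0-\bar R+\varepsilon\operatorname{Div}(\mathbb K\nabla w+\partial_t\mathsf a+\Upsilon).\tag{6.7}$$
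Apply Lemma 5 to $h=\partial^\alpha w$ for $|\alpha|\le7$. Computing $S$ from (5.5) gives
$$\|S\|\lesssim\big(\|\bar V\|_{W^{8,\infty}}+\|w\|_{W^{1,\infty}}\big)\big(\|w\|_{H^7}+\mathfrak k\big)+\|(\bar R,\nabla\Xi,\varepsilon\mathcal B\bar V)\|_{H^7},$$
so $\|S\|_{L^2L^2}\lesssim\chi$. By (6.6), the first three terms on the right of Lemma 5 are $O(\varepsilon\chi^2)$.

For the last term, put
$$\mathfrak r=\|\bar V\|_{W^{8,\infty}}\|w\|_{H^7}+\big(\|w\|_{W^{1,\infty}}+\mathcal G_\sigma\big)\mathfrak k,\qquad\text{so that}\quad\|\mathfrak r\|_{L^1}\lesssim\sqrt\varepsilon X^2.$$
The product and commutator estimates give
$$R=\partial^\alpha(R_0-\bar R)-(0,\partial^\alpha(w_u\times w_B),0,0,0)+O_{L^2}(\mathfrak r),\qquad\mathcal T\lesssim\mathfrak r\|w\|_{H^7}.$$
Here we used that $\mathfrak k$ controls $w_n$ itself. The pairing of $\partial^\alpha(w_u\times w_B)$ with $\rho\,\partial^\alpha w_u$ vanishes for $\alpha=0$ and is $O(\mathfrak r\|w\|_{H^7})$ otherwise. By (4.2) and (6.5), $\varepsilon X_3^2\lesssim\varepsilon\chi^2+\varepsilon(\delta+X^2)X_3$. Hence $X_3\lesssim\chi$.

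### Step 4. Entropy and vorticity

Since $\rho^{-1}\nabla(\rho\theta)=\frac52\nabla\theta-\theta\nabla s$, equation (5.5) gives
$$
\begin{aligned}
\partial_ts+u\cdot\nabla s&=-\operatorname{div}\Xi_2+O(V^\flat)\nabla\Xi,\\
\partial_ty&=\mathbb P\big(u\times Y+\vartheta\nabla s-\operatorname{div}\Xi_1+O(V^\flat)\nabla\Xi\big).
\end{aligned}\tag{6.8}
$$
Write $\equiv$ for equality modulo terms $R_1+\Delta R_2$ with
$$\|R_1\|_{L^1H^2}\lesssim\varepsilon\chi,\qquad\|R_2\|_{L^2H^3}\lesssim\varepsilon^{3/2}\chi.$$
The terms $w\nabla s$, $(s,y)\nabla\bar V$, $\nabla\Theta_0$, $O(V^\flat)\nabla\Xi$ and $\varepsilon\nabla^2\mathsf a'$ are all $\equiv0$. Also
$$\mathbb P(\bar\vartheta\nabla s)=-\mathbb P(s\nabla\bar\vartheta),\qquad\mathbb P(\bar u\times Y)=-\mathbb P\Big(\bar u\cdot\nabla y+\sum_jy_j\nabla\bar u_j\Big).$$
Inserting (5.6), we find
$$
\begin{aligned}
\partial_ts+\bar u\cdot\nabla s&\equiv\varepsilon\kappa\Delta\vartheta+\varepsilon\partial_t\operatorname{div}\mathsf a_2,\\
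\partial_ty+\mathbb P(\bar u\cdot\nabla y)&\equiv\mathbb P(w_u\times Y)+\varepsilon\nu\Delta\mathbb Pu+\varepsilon\partial_t\mathbb P\operatorname{div}\mathsf a_1 .
\end{aligned}
$$

The oscillating parts of $\vartheta$ and $\mathbb Pu$ are time derivatives. Indeed, the equations for $\operatorname{div}u$ and $\mathbb PE$ can be written as
$$
\begin{aligned}
\tfrac32\Lambda_e^2\vartheta&=J^2(s+\phi(V))+\partial_t\operatorname{div}u-\operatorname{div}\big(\mathcal N_u(V)-\rho^{-1}\operatorname{div}\Xi_1\big),\\
\Lambda_b^2\mathbb Pu&=\partial_t\mathbb PE-c^2\Delta y-\mathbb P(nu).
\end{aligned}
$$
We have $\|\nabla^2(\phi(V),\mathcal N(V))\|_{H^2}\lesssim\|V\|_{W^{1,\infty}}\|\nabla^2V\|_{H^3}$. Splitting the first factor into $\bar V$ and $w$ shows that its time integral is $O(X^2)$. So the nonlinear terms above contribute errors of type $R_1$, and the $\Xi_1$ term contributes an error of type $R_2$.

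Define $s'=s-\varepsilon e_s$ and $y'=y-\varepsilon e_y$, where
$$e_s=\operatorname{div}\mathsf a_2+\tfrac23\kappa\Delta\Lambda_e^{-2}\operatorname{div}u,\qquad e_y=\mathbb P\operatorname{div}\mathsf a_1+\nu\Delta\Lambda_b^{-2}\mathbb PE.$$
Then $\|(e_s,e_y)\|_{L^\infty H^5}+\sqrt\varepsilon\|(e_s,e_y)\|_{L^2H^5}\lesssim\chi$. Consequently
$$
\begin{aligned}
\partial_ts'+\bar u\cdot\nabla s'-\tfrac23\varepsilon\kappa\Delta J^2\Lambda_e^{-2}s'&\equiv0,\\
\partial_ty'+\mathbb P(\bar u\cdot\nabla y')+\varepsilon\nu c^2\Delta^2\Lambda_b^{-2}y'&\equiv\mathbb P(w_u\times Y).
\end{aligned}
$$
Pair these equations with $(1+\Delta^2)s'$ and $(1+\Delta^2)y'$. Since $\|\bar V\|_{L^1W^{2,\infty}}\lesssim\delta$, we obtain
$$\varepsilon^2X_4^2\lesssim\varepsilon^2\chi^2+\sup_{t\le T}\Big|\int_0^t\langle w_u\times Y,(1+\Delta^2)y'\rangle\Big|.$$
We show that the last term is $O(\varepsilon^2X^3)$.

The $\Delta^2$ part is bounded by $\int\|w\|_{\mathbb S}\big(\|y\|_{H^2}+\|\nabla^3y\|\big)\|\Delta y'\|\lesssim\varepsilon^2X^3$. In the remaining part, replacing $y'$ by $y$ costs $\varepsilon\int\|w\|_\infty\|Y\|\|e_y\|\lesssim\varepsilon^2X^3$.

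For $\int\langle w_u\times Y,y\rangle$ we use the oscillation of $w_u$. Let $\mathsf T=\Lambda_b^{-2}\mathbb P+(1-\mathbb P)$. The $E$-component of (6.7), with $w_B=\operatorname{curl}w_u-Y+\bar Y$, gives
$$w_u=\partial_t\mathsf Tw_E+u_1+u_2,\qquad u_1=c^2\mathsf T\operatorname{curl}(Y-\bar Y),\qquad u_2=-\mathsf T(nu-\bar n\bar u-\bar R_E).$$
We have $\|y\|_{L^\infty H^2}\le\varepsilon X$, and
$$\|u_1\|_{L^2L^2}+\|u_2\|_{L^1L^2}+\|Y\|_{L^2L^\infty}+\|\mathsf Tw_E\|_{L^\infty L^2\cap L^2L^\infty}+\|\partial_ty\|_{L^2H^1}\lesssim\sqrt\varepsilon X.$$
The bound on $\partial_ty$ comes from (6.8). So $u_1$ and $u_2$ contribute $O(\varepsilon^2X^3)$. After an integration by parts in time, $\partial_t\mathsf Tw_E$ contributes at most a constant times
$$\|w\|_{L^\infty L^2}\|y\|_{L^\infty H^2}^2+\|\mathsf Tw_E\|_{L^2L^\infty}\|\partial_ty\|_{L^2H^1}\|y\|_{L^\infty H^1}\lesssim\varepsilon^2X^3.$$
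Hence $X_4\lesssim\chi$.

### Step 5. The space-time norm

**Lemma 6.** *If $(\partial_t+i\Lambda)z=R_1+\operatorname{div}R_2+R_3$, with $\hat R_3$ supported in $|\xi|\le2$, then*
$$\|z\|_{L^2W^{3,6}}\lesssim\|z(0)\|_{H^4}+\sqrt\varepsilon\|\nabla z\|_{L^2H^4}+\|R_1\|_{L^1H^4}+\varepsilon^{-1/2}\|R_2\|_{L^2H^4}+\|R_3\|_{L^{4/3}L^{3/2}}.$$

*Proof.* We use frequency-dependent time intervals, as in [BGT]. For the Littlewood–Paley piece $z_k$, $k\in\mathbb Z$, cut time into intervals of length $\tau=(\varepsilon4^k)^{-1}$. On the first interval, apply (2.3) from $t_0=0$. On each later interval, start from a time in the preceding interval $I$ at which
$$\|z_k\|^2\le\tau^{-1}\int_I\|z_k\|^2\approx\varepsilon\int_I\|\nabla z_k\|^2.$$
On each interval, $\|\operatorname{div}R_{2,k}\|_{L^1L^2}\lesssim\varepsilon^{-1/2}\|R_{2,k}\|_{L^2L^2}$. Now sum the squares over the intervals and over $k$. This is legitimate by the Littlewood–Paley and Minkowski inequalities, since all the exponents of the sources are at most $2$. ∎

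Apply Lemma 6 to $z=\Pi^j_\pm(w-\varepsilon\operatorname{Div}\mathsf a)$, using (6.7). By (6.1) and (6.6), $\|\nabla z\|_{L^2H^4}\lesssim\chi$. The terms in divergence form are $\varepsilon\operatorname{Div}(\mathbb K\nabla w+\Upsilon)-\varepsilon\mathcal A\operatorname{Div}\mathsf a$, so $\|R_2\|_{L^2H^4}\lesssim\varepsilon\chi$.

Let $R_3$ be the low-frequency part of the contribution of $w_u\times Y$. Then
$$\|R_3\|_{L^{4/3}L^{3/2}}\lesssim\|w\|_{L^2L^6}\|Y\|_{L^4L^2}\lesssim\varepsilon^{5/4}X^2.$$
The rest of $w_u\times w_B$ is bounded in $H^4$ by $\|w\|_\infty(\|\nabla^2w\|_{H^2}+\|\nabla w_u\|+\|\bar Y\|)$. The other terms of $\mathcal N(V)-\mathcal N(\bar V)$ are $O(\mathfrak r)$ in $H^4$. Thus $\|R_1\|_{L^1H^4}\lesssim\sqrt\varepsilon\chi$, and $\|(1-\Pi_0)w\|_{L^2\mathbb S}\lesssim\sqrt\varepsilon\chi$.

For $\Pi_0w$, use (2.1) and the identity $\frac32w_\vartheta-w_n=s-s(\bar V)+\phi(V)-\phi(\bar V)$. They give
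$$\|\Pi_0w\|_{\mathbb S}\lesssim\|\nabla s\|_{H^2}+\|\nabla^2y\|_{H^1}+\|(s(\bar V),\bar Y)\|_{H^3}+X\|w\|_{\mathbb S}.$$
By Step 4 and (4.2), $X_5\lesssim\chi$.

### Step 6. Decay on the viscous time scale

*First derivatives of $V$.* Apply Lemma 5 to $h=\varpi\partial_iV$, with $\mathsf b=\varpi\partial_i\mathsf a$ and $\Psi=\varpi\partial_i\Upsilon-\varpi'\partial_i\mathsf a$. We have
$$\|\nabla\Theta\|\lesssim\mathfrak n(\mathcal G_\sigma+\varepsilon\|V\|_\infty),\qquad\|\nabla\mathcal N(V)\|\lesssim\mathfrak n\|V\|_{W^{1,\infty}}.$$
So the first three terms on the right of Lemma 5 are $O(\chi^2)$. The part $\varpi'\partial_iV$ of $R$ contributes $O(\varepsilon\|\nabla V\|_{L^2L^2}^2)=O(\chi^2)$.

Next we use $\|\nabla V^\flat\|_{L^4}^2+\|n\|_{L^4}^2\lesssim\|V\|_\infty\|\mathfrak D\nabla V\|$, which holds because $n=-\operatorname{div}E$. Writing $B=\operatorname{curl}u-Y$, all the remaining terms except $\varpi^2\langle u\times\partial_iY,\partial_iu\rangle$ are bounded by
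$$\varpi^2\big(\|V\|_\infty+\mathcal G_\sigma\big)\,\mathfrak n\,\|\mathfrak D\nabla V\|.$$
This has time integral $O(X^3)$. For the part $\|\bar V\|_\infty\in L^1_t$, use $\|\mathfrak D\nabla V\|\lesssim\mathfrak n$. For the rest, use that $\|w\|_\infty+\mathcal G_\sigma$ has $L^2_t$ norm $O(\sqrt\varepsilon X)$.

For the exceptional term, integrate by parts in $x_i$ and use (6.1):
$$\int\varpi^2|\langle u\times Y,\partial_i^2u\rangle|\lesssim\int\varpi^2\|Y\|\|\nabla u\|^{1/2}\|\nabla^2u\|^{3/2}\lesssim\varepsilon^{3/4}X\cdot X^{1/2}(\varepsilon^{-1/2}X)^{3/2}=X^3.$$
Therefore
$$\|\varpi\nabla V\|_{L^\infty L^2}+\sqrt\varepsilon\|\varpi\mathfrak D\nabla V\|_{L^2L^2}\lesssim\chi.\tag{6.9}$$

*Kinetic terms.* Put $G_2=(\|V\|_\infty+\mathcal G_\sigma)\mathfrak n$. By (4.1),
$$\varepsilon^{-1}\int\varpi^2G_2^2\,\mathbf 1_{\varepsilon t\ge1}\,dt+\int t\,G_2^2\,dt\lesssim X^2\int t\|\bar V\|_\infty^2+\varepsilon^{-1}X^2\int\big(\|w\|_\infty^2+\mathcal G_\sigma^2\big)\lesssim X^4.$$
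Splitting $f=\mathfrak m+g$ shows that $G_2$ bounds $\nabla^2\Gamma(f,f)$ and $\nabla^2\mathcal Zf$ in the norm dual to $\|\cdot\|_\sigma$. It also bounds $\|\nabla^2\mathfrak m^\perp\|_\sigma$. The unweighted energy estimates for (5.3) and (5.4) are therefore
$$\frac d{dt}\|\nabla^2(f,E,cB)\|^2+\frac{c_0}\varepsilon\|\nabla^2g\|_\sigma^2\lesssim\varepsilon^{-1}G_2^2+G_2\|\nabla^2V^\flat\|,$$
$$\frac d{dt}\|\nabla g\|^2+\frac{c_0}\varepsilon\|\nabla g\|_\sigma^2\lesssim\varepsilon\|\nabla^2V^\flat\|^2+\varepsilon\|\nabla^2g\|_\sigma^2+\varepsilon^{-1}\mathfrak n^2\mathcal G_\sigma^2.$$
Multiply both by $\varepsilon t$ and integrate. The right sides give $O(\chi^2)$, by (6.9) and the bound on $\int tG_2^2$. Differentiating the factor $\varepsilon t$ gives $\varepsilon\int\mathfrak n^2\lesssim\chi^2$.

The same norms without the time weight were bounded in Steps 1 and 3. Since $\|\nabla^2(V^\flat,g)\|\lesssim\|\nabla^2f\|$, we conclude that $X_6\lesssim\chi$.

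### Step 7. The velocity weight

Put $T_0=\varepsilon^{-2}$. By Hölder's inequality,
$$\sqrt\varepsilon\int_0^{T_0}\|E\|_\infty^{3/2}\lesssim\sqrt\varepsilon\,T_0^{1/4}X^{3/2}=X^{3/2}.$$
For later times, Bernstein's inequality gives $\|E\|_\infty^2\lesssim\|E\|_{W^{1,6}}\|\nabla^2J^{-1}E\|$. We have $\|E\|_{L^2W^{1,6}}\lesssim X$. So the definition of $X_6$ gives $\int_S^{2S}\|E\|_\infty^2\lesssim X^2\varepsilon^{-1}S^{-1/2}$, and hence
$$\sqrt\varepsilon\int_S^{2S}\|E\|_\infty^{3/2}\lesssim X^{3/2}\varepsilon^{-1/4}S^{-1/8}.$$
All these integrals are restricted to $[0,T]$. The sum over $S=2^kT_0$, $k\ge0$, is $O(X^{3/2})$. This proves Proposition 4. ∎

## 7. Proof of Theorem 1

For small $\varepsilon_0$ and $\delta_0$, Proposition 4 and continuity give $X\lesssim\delta$ and $q\ge\frac1{60}$ on the whole interval of existence. Hence the solution is global.

Item 2 follows from the bound on $X_3$, from (6.4), and from Lemma 3. Item 3 is contained in the bound on $X_6$.

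By (3.1) and the multiplier bounds of §4,
$$\|(1-e^{-\varepsilon tD})U\|_{W^{6,100}}\lesssim\delta\min(1,\varepsilon t)\langle t\rangle^{-r}\le\delta\sqrt\varepsilon,\qquad\|(1-e^{-\varepsilon tD})U\|_{H^7}\lesssim\delta\varepsilon t.$$
Together with item 2 and Sobolev embedding, these give item 1 and the upper bound in item 4.

Finally, $D$ commutes with $\mathcal A$, and $e^{t\mathcal A}U(t)\to U_+$ in $L^2$. So item 2 gives
$$\liminf_{\varepsilon\to0}\|(V-U)(\tau/\varepsilon)\|\gtrsim\|(1-e^{-\tau D})U_+\|.$$
The right side is positive, because $U_+\ne0$ and $d_e,d_b>0$ for $\xi\ne0$. ∎

## References

- [BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).
- [D] R. Duan, *Global smooth dynamics of a fully ionized plasma with long-range collisions*, Ann. Inst. H. Poincaré Anal. Non Linéaire 31 (2014).
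- [DYY] R. Duan, D. Yang, H. Yu, *Compressible Euler–Maxwell limit for global smooth solutions to the Vlasov–Maxwell–Boltzmann system*, arXiv:2207.01620.
- [DYZ] R. Duan, T. Yang, H. Zhao, *Global solutions to the Vlasov–Poisson–Landau system*, arXiv:1112.3261.
- [GM] P. Germain, N. Masmoudi, *Global existence for the Euler–Maxwell system*, arXiv:1107.1595.
- [G1] Y. Guo, *The Landau equation in a periodic box*, Comm. Math. Phys. 231 (2002).
- [G2] Y. Guo, *The Vlasov–Poisson–Landau system in a periodic box*, J. Amer. Math. Soc. 25 (2012).
- [GJ] Y. Guo, J. Jang, *Global Hilbert expansion for the Vlasov–Poisson–Boltzmann system*, arXiv:0910.5512.
- [GX] Y. Guo, Q. Xiao, *Global Hilbert expansion for the relativistic Vlasov–Maxwell–Boltzmann system*, arXiv:2001.11933.
- [H] L. Hörmander, *The Analysis of Linear Partial Differential Operators II*, Springer, 1983.
- [IP] A. Ionescu, B. Pausader, *Global solutions of quasilinear systems of Klein–Gordon equations in 3D*, J. Eur. Math. Soc. 16 (2014).
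- [KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
- [LLXZ] Y. Lei, S. Liu, Q. Xiao, H. Zhao, *Global Hilbert expansion for some non-relativistic kinetic equations*, arXiv:2310.11745.
- [LXZ] S. Liu, Y. Xu, F. Zhou, *Global dynamics and the diffusive limit of the one-species non-cutoff Vlasov–Maxwell–Boltzmann system*, arXiv:2611.19239.
- [LYY] T.-P. Liu, T. Yang, S.-H. Yu, *Energy method for Boltzmann equation*, Physica D 188 (2004).
- [MNO] S. Machihara, K. Nakanishi, T. Ozawa, *Small global solutions and the nonrelativistic limit for the nonlinear Dirac equation*, Rev. Mat. Iberoamericana 19 (2003).
- [OWX] Z. Ouyang, L. Wu, Q. Xiao, *Hilbert expansion for Coulomb collisional kinetic models*, arXiv:2207.00126.
- [RS] F. Rousset, C. Sun, *Stability of equilibria uniformly in the inviscid limit for the Navier–Stokes–Poisson system*, arXiv:1911.08978.
- [SG] R. Strain, Y. Guo, *Exponential decay for soft potentials near Maxwellian*, Arch. Ration. Mech. Anal. 187 (2008).
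- [SK] Y. Shizuta, S. Kawashima, *Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation*, Hokkaido Math. J. 14 (1985).
- [W] Y. Wang, *The two-species Vlasov–Maxwell–Landau system in $\mathbb R^3$*, Ann. Inst. H. Poincaré Anal. Non Linéaire 32 (2015).
- [YZW] Q. Ye, F. Zhou, W. Wu, *Global compressible Euler–Poisson limit of the ionic Vlasov–Poisson–Boltzmann system for all cutoff potentials*, arXiv:2601.08409.
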